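\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\def\ep{\varepsilon}
\def\R{\mathbb R}
\def\Cat{\mathcal C}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\arccosh}{arccosh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{The catenoid threshold in mean curvature flow:\\ shrinking, steady and growing necks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study the mean curvature flow of a symmetric hypersurface of revolution in $\R^{n+1}$, made of two monotone sheets of sublinear growth joined by a neck. The neck pinches in finite time, opens faster than $\sqrt t$, or is critical. Critical flows exist for all prescribed ends. When the ends satisfy a doubling condition, we prove that every critical flow is a sharp threshold and converges after rescaling to the catenoid, and we find the exact asymptotics of its neck radius. In particular, the immortal flow of Chen and Sun, which tends to a plane of multiplicity two in $\R^3$, has neck radius asymptotic to $2h/\ln t$, where $2h$ is the distance between its ends. We also answer their question on the growth of the ends: a critical flow in $\R^3$ tends to the double plane if and only if its ends have height $o(\ln r)$. The proofs combine barriers with a maximum principle for the flux.
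\end{abstract}

\section{Introduction}

We study the long-time behavior of a hypersurface $M_t\subset\R^n\times\R$, $n\ge2$, which moves by mean curvature and consists of two sheets $z=\pm u(r,t)$, $r=|x|$, joined along a neck of radius $\lambda(t)$. The height $u$ solves
\begin{equation}\label{eq}
u_t=Q[u]:=\frac{u_{rr}}{1+u_r^2}+\frac{n-1}{r}\,u_r,\qquad r>\lambda(t),
\end{equation}
and is initially increasing and sublinear in $r$. A narrow neck pinches and a wide one opens. We describe the flows in between, and show that the growth of the ends determines the size of their neck.

\medskip

Flows of hypersurfaces of revolution were studied by Altschuler, Angenent and Giga \cite{AAG}, with catenoids among the comparison surfaces. The catenoid is unstable. Mramor and Payne \cite{MP} constructed ancient flows leaving it on either side, and described symmetric eternal flows with bounded curvature and a sign on the mean curvature.

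Bamler and Kleiner \cite{BK} proved that singularities of closed embedded surfaces in $\R^3$ have multiplicity one. Chen and Sun \cite{CS} showed that higher multiplicity can occur at infinite time: they found a flow of the above type in $\R^3$, with bounded ends, which exists forever and tends to a plane of multiplicity two. Examples in other manifolds followed \cite{CS2,Chen}. In \cite[Section 1.1]{CS}, Chen and Sun expect that there are also examples with unbounded ends, and leave open how much the ends can grow. They suggest that faster growth may produce a static catenoid, and they anticipate that convergence to the double plane is not generic. To our knowledge, neither the rate nor the blow-up model of their singularity was known. Rates for infinite-time singularities have been studied for Lagrangian flows \cite{STW,LT}.

We settle these questions in the symmetric class of \cite{CS}, in every dimension. The asymptotics below hold for all threshold flows with the given ends, and require no closeness to a catenoid at the initial time.

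\medskip

A \emph{neck} is a hypersurface $M=\{r=R(z)\}$, where $R:(-b,b)\to(0,\infty)$, $0<b\le\infty$, is smooth and even, $R'>0$ on $(0,b)$, and $R(z)\to\infty$ as $z\to b$. We put $R=\infty$ outside $(-b,b)$. The \emph{radius} of $M$ is $\lambda=R(0)$. Its \emph{height} $u$ is the inverse of $R|_{[0,b)}$, extended by $0$ on $[0,\lambda]$. We write $K=\{r\ge R(z)\}$ for the region between the sheets.

\begin{assumption}[Initial hypersurface]\label{ass}
$M_0$ is a neck whose second fundamental form is bounded, as is each of its derivatives. Its height $u_0$ has bounded slope near infinity, and $u_0(r)=o(r)$ as $r\to\infty$.
\end{assumption}

We denote by $(M_t)_{0\le t<T}$ its maximal flow. We say that a nondecreasing function $f$ is \emph{doubling} if $f(2r)\le Df(r)$ for some $D$ and all large $r$.

The catenoid $\Cat_\mu$ of radius $\mu$ is the neck with height
\[
c_\mu(r)=\int_\mu^r\frac{ds}{\sqrt{(s/\mu)^{2n-2}-1}},\qquad r\ge\mu .
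\]
We write it also as $\{r=R_\mu(z)\}$. If $n=2$ then $c_\mu(r)=\mu\arccosh(r/\mu)$. If $n\ge3$ then $b_n:=c_1(\infty)$ is finite. Finally, for large $t$, let
\begin{equation}\label{law}
m(t):=\frac1{(4\pi t)^{n/2}}\int_{\R^n}e^{-\frac{|x|^2}{4t}}u_0(|x|)\,dx,
\qquad
\lambda_*(t):=\begin{cases}\dfrac{m(t)}{\ln\big(\sqrt t/m(t)\big)}&\text{if }n=2,\\[10pt] m(t)/b_n&\text{if }n\ge3.\end{cases}
\end{equation}

\begin{theorem}[Size and shape of the neck]\label{th:main}
Under Assumption \ref{ass}, exactly one of the following holds.
\begin{enumerate}
\item[(a)] The flow \emph{pinches}: $T<\infty$ and $\lambda(t)\to0$ as $t\to T$.
\item[(b)] The flow \emph{opens}: $T=\infty$ and $\lambda(t)/\sqrt t\to\infty$.
\item[(c)] The flow is \emph{critical}: $T=\infty$ and $\lambda(t)/\sqrt t\to0$.
\end{enumerate}
If the flow is critical and $u_0$ is doubling, then as $t\to\infty$,
\[
\lambda(t)\sim\lambda_*(t)\qquad\text{and}\qquad \lambda(t)^{-1}M_t\to\Cat_1\ \text{ smoothly on compact sets.}
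\]
\end{theorem}

For instance, let $n=2$ and $u_0(r)\sim A(\ln r)^k$ with $A>0$, $k\ge0$. A critical flow then satisfies $\lambda(t)\sim A(\frac12\ln t)^{k-1}$.
\begin{itemize}
\item If $k<1$, the neck shrinks and forms a singularity at infinite time.
\item If $k=1$, the flow converges to the static catenoid $\Cat_A$.
\item If $k>1$, the neck grows without bound, but keeps the shape of a catenoid.
\end{itemize}
If $u_0(r)\sim Ar^\alpha$ with $0<\alpha<1$, then $m(t)\sim A\,\Gamma(\frac{n+\alpha}2)\Gamma(\frac n2)^{-1}(4t)^{\alpha/2}$, and for $n=2$ we get $\lambda(t)\sim 2m(t)/((1-\alpha)\ln t)$.

\begin{theorem}[Existence and sharpness of the threshold]\label{th:threshold}
Let $M_0$ satisfy Assumption \ref{ass}.
\begin{enumerate}
\item[(i)] There is a neck, equal to $M_0$ outside a compact set, whose flow is critical.
\item[(ii)] Suppose that the flow of $M_0$ is critical, that $\widetilde M_0$ also satisfies Assumption \ref{ass}, and that both heights are doubling. Then the flow of $\widetilde M_0$ pinches if $\widetilde K_0\supsetneq K_0$, and opens if $\widetilde K_0\subsetneq K_0$.
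\end{enumerate}
\end{theorem}

So a strictly ordered family of such data contains at most one critical element. We say that a flow \emph{tends to the double plane} if $T=\infty$, $\lambda(t)\to0$, and $u(\cdot,t)\to0$ smoothly on compact subsets of $(0,\infty)$. The next result needs no doubling condition.

\begin{theorem}[The double plane]\label{th:plane}
Under Assumption \ref{ass}, the flow tends to the double plane if and only if it is critical, $n=2$, and $u_0(r)=o(\ln r)$ as $r\to\infty$. If in addition $u_0(\infty)=h<\infty$, then as $t\to\infty$,
\begin{equation}\label{CSrate}
\lambda(t)\sim\frac{2h}{\ln t},\qquad u(r,t)\sim\frac{2h\ln\ln t}{\ln t}\quad\text{for each fixed }r>0.
\end{equation}
\end{theorem}

The flow of \cite{CS} has increasing and bounded height. By interior estimates it satisfies Assumption \ref{ass} from any positive time on. Hence it obeys \eqref{CSrate}, and its singularity is modeled on the catenoid.

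\medskip

The law \eqref{law} is a geometric counterpart of the rates predicted by Fila and King \cite{FK} for the energy-critical heat equation. We match barriers to a linear estimate at distance $\sqrt t$, and conclude with a Liouville theorem. This technique was used for Fisher--KPP fronts in \cite{HNRR}, and for tail-dependent asymptotics in \cite{AGX}. Here the limiting profile is unstable, so barriers for the height do not by themselves locate the neck. The additional ingredient is a maximum principle for the flux. When the flux is extremal at the neck, the flow lies on one side of a catenoid, and we show that this cannot persist.

\paragraph{Outline of the paper.} Section \ref{s:tools} contains the formal matching and the basic tools. We prove the trichotomy and the upper estimate in Section \ref{s:upper}, and the lower estimate in Section \ref{s:lower}. Section \ref{s:conv} completes the proof of Theorem \ref{th:main}. Theorems \ref{th:threshold} and \ref{th:plane} are proved in Sections \ref{s:threshold} and \ref{s:plane}.

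\section{Formal matching and basic tools}\label{s:tools}

\paragraph{The formal matching.} This paragraph is not used in the proofs. At distance $\sqrt t$ from the axis the sheets are nearly flat, so \eqref{eq} is close to the heat equation. A hole of radius $o(\sqrt t)$ has negligible capacity. One therefore expects $u(\delta\sqrt t,t)\approx m(t)$ for small $\delta$. Closer to the axis the flow has time to equilibrate, so $u\approx c_{\lambda(t)}$. The relation $c_\lambda(\delta\sqrt t)\approx m(t)$ gives \eqref{law}.

\paragraph{Standard facts.} A \emph{flow of necks} is a smooth proper mean curvature flow whose time slices are necks. It is \emph{immortal} if it exists for all future times, and \emph{eternal} if it exists for all $t\in\R$. It satisfies
\begin{equation}\label{eqR}
R_t=\frac{R_{zz}}{1+R_z^2}-\frac{n-1}R .
\end{equation}
Since $R_{zz}(0,t)\ge0$,
\begin{equation}\label{mono}
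\lambda(t)^2+2(n-1)t\quad\text{is nondecreasing.}
\end{equation}
We use the following known results.
\begin{enumerate}
\item[(F1)] Under Assumption \ref{ass} there is a unique maximal flow with bounded curvature on compact subintervals of $[0,T)$. On such subintervals it depends continuously on $M_0$, and its curvature is unbounded if $T<\infty$; see \cite{EH,CY}. It is a flow of necks: uniqueness preserves the symmetries, and the maximum principle preserves the signs of the radial and vertical components of the normal, as in \cite{AAG,CS}. Inclusions between the regions $K_t$ are preserved. (Apply the avoidance principle \cite{White} to parallel hypersurfaces, and pass to the limit.)
\item[(F2)] There is a self-shrinking torus $S^1\times S^{n-1}$ of revolution about the $z$-axis \cite{Ang}. Every slab contains a compact convex ancient flow, symmetric about the midplane of the slab \cite{BLT}.
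\item[(F3)] If a graph moves by mean curvature over $B_\rho\times[-\rho^2,0]$, with height between $0$ and $\delta\rho$, $\delta\le1$, then its $j$-th spatial derivatives at $(0,0)$ are at most $C_j\delta\rho^{1-j}$. This follows from the interior gradient estimate \cite{CM}, the curvature estimates \cite{EH} and linear theory.
\end{enumerate}

If $w\ge0$, a positive maximum of $u-w$ lies where $u>0$. Hence nonnegative supersolutions of \eqref{eq} may be compared with $u$ across the neck. Subsolutions will be used only in regions where $r\ge\lambda(t)$. As usual, weak differential inequalities are made strict by adding a small multiple of $t$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] There is $C_0=C_0(n)\ge1$ such that every immortal flow of necks satisfies
\begin{equation}\label{cone}
u(r,t)\le C_0r .
\end{equation}
\item[(ii)] Under Assumption \ref{ass}, for every $\ep>0$ there is $C_\ep$ such that
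\begin{equation}\label{sublin}
u(r,t)\le\ep(r+\sqrt t)+C_\ep .
\end{equation}
The same constants serve for all data with smaller height.
\item[(iii)] Under Assumption \ref{ass}, for every $\tau>0$ there are $L,h>0$ such that $u(L,t)\ge h$, and so $\lambda(t)<L$, for $t\in[0,\tau]\cap[0,T)$. The same constants serve for all data equal to $M_0$ outside a fixed compact set.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Scale the torus of (F2) so that it lies in $\{r>1\}$, and choose $C_0$ so that it lies in $\{|z|<C_0\}$. If $u(r_0,t_0)>C_0r_0$, its dilation by $r_0$ lies in the interior of $K_{t_0}$. It stays in $K_t$ and shrinks to the origin in finite time. This is impossible for an immortal flow of necks.

(ii) If $F$ is increasing and concave, $w=F(r^2+2nt)$ satisfies $Q[w]\le2nF'=w_t$. On compact time intervals the speed is bounded, so $u$ grows at most linearly. Compare $u$ with $\ep\sqrt{1+r^2+2nt}+C_\ep+\eta(r^2+2nt)$, let $\eta\to0$, and rename $\ep$.

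(iii) For large $r_1$, $K_0$ contains $\{r\ge r_1,\ |z|\le u_0(r_1)\}$. Place in its interior a slice of the convex ancient flow of (F2) which survives longer than $\tau$. By avoidance, $K_t$ contains a fixed ball centered on $\{z=0\}$ for $t\le\tau$.
\end{proof}

\paragraph{The flux.} Write $u_r=\tan\theta$ and set
\[
p:=\sin\theta=(1+R_z^2)^{-1/2},\qquad \Phi:=r^{n-1}p .
\]
This is the classical first integral of the catenoid: $\Phi\equiv\mu^{n-1}$ on $\Cat_\mu$. On any neck, $\Phi$ is positive and continuous on $[\lambda,\infty)$, with $\Phi(\lambda)=\lambda^{n-1}$. Integrating the slope gives
\begin{equation}\label{order}
\Phi\ge\lambda^{n-1}\ \text{ on }[\lambda,L]\quad\Longrightarrow\quad u\ge c_\lambda\ \text{ on }[\lambda,L],
\end{equation}
and the same holds with both inequalities reversed. From $u_t=r^{1-n}\Phi_r/\cos\theta$ and $\Phi_t=r^{n-1}\cos^3\theta\,u_{rt}$ we obtain
\begin{equation}\label{flux}
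\Phi_t=(1-p^2)\Phi_{rr}-\frac{n-1}r\,\Phi_r+r^{1-n}p\,\Phi_r^2,\qquad r>\lambda(t).
\end{equation}
There is no term of order zero, and the last term is nonnegative.

\begin{lemma}\label{lem:flux}
If a flow of necks has $\lambda\ge\nu>0$ on $[t_1,t_2]$, then
\[
\Phi(r,t)\ge\frac{\nu^{n-1}}2\erfc\frac{r-\nu}{\sqrt{3(t-t_1)}},\qquad r\ge\lambda(t),\quad t_1<t\le t_2 .
\]
\end{lemma}

\begin{proof}
The right-hand side $\Psi$ is convex and decreasing in $r\ge\nu$, and $\Psi_t=\frac34\Psi_{rr}$. It vanishes initially and at infinity, and $\Psi<\Phi$ at the neck. At a point where $\Phi<\Psi$, $\Phi_r=\Psi_r$ and $\Phi_{rr}\ge\Psi_{rr}$, we have $p\le\frac12$, so \eqref{flux} gives $\Phi_t\ge\frac34\Psi_{rr}=\Psi_t$. The maximum principle applies.
\end{proof}

\begin{lemma}\label{lem:compact}
\begin{enumerate}
\item[(i)] Let $0<\nu<\Lambda$. Consider a sequence of immortal flows of necks such that, on each compact time interval, all but finitely many are defined and satisfy $\nu\le\lambda\le\Lambda$. Then a subsequence converges smoothly on compact sets to an eternal flow of necks.
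\item[(ii)] Under Assumption \ref{ass}, if $T<\infty$ then $\lambda(t)\to0$ as $t\to T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lemma \ref{lem:flux} bounds $p$ from below on $\{r\le L\}$. So $\min(R,L)$ is uniformly Lipschitz in $z$, for each $L$. Comparison with shrinking spheres makes it uniformly $\frac12$-H\"older in $t$. Interior estimates for \eqref{eqR} then bound all derivatives locally in $\{R<L\}$. A subsequence converges to a continuous function with values in $(0,\infty]$, which solves \eqref{eqR} where it is finite and is nondecreasing in $|z|$. By \eqref{cone} it is at least $|z|/C_0$. The strong maximum principle gives $R_z>0$ for $z>0$, so the slices are necks.

(ii) By \eqref{mono} and Lemma \ref{lem:basic}(iii), $\lambda$ has a finite limit at $T$. Suppose it is positive. The argument for (i) bounds the curvature on $\{r\le L\}\times[T/2,T)$ for each $L$. Far from the axis the sheets are graphs with bounded initial slope, and the local gradient and curvature estimates \cite[Theorems 2.1 and 3.1]{EH} bound the curvature there. This contradicts (F1).
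\end{proof}

\section{The upper estimate on the neck}\label{s:upper}

In this section $f\ge u_0$ is a nondecreasing doubling function with $f(r)=o(r)$, and $m,\lambda_*$ are defined by \eqref{law} with $f$ in place of $u_0$. We will take $f=u_0$ except in Section \ref{s:plane}. Doubling implies that $m(t)$ is comparable to $f(\sqrt t)$ for large $t$. Hence $m(t)$ and $\lambda_*(t)$ are $o(\sqrt t)$, and $\lambda_*(t)$ is comparable to $\lambda_*(t_0)$ on $[t_0/2,2t_0]$. For large $t_0$ we write
\[
m_0=m(t_0),\qquad \mu=\lambda_*(t_0),\qquad N=\sqrt{t_0}/m_0,
\]
so that $N\to\infty$ as $t_0\to\infty$.

\begin{proposition}[Upper estimate]\label{prop:upper}
Let Assumption \ref{ass} hold and let the flow be critical. For each $\ep\in(0,\frac13]$ there is $\delta\in(0,\frac12)$ such that, for large $t_0$ and $|t-t_0|\le\delta t_0/2$,
\begin{equation}\label{up1}
u(r,t)\le(1+\ep)m_0\qquad\text{for }r\le\delta\sqrt{t_0}.
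\end{equation}
If $n=2$ we also have, with $\sigma=(1+3\ep)\mu$,
\begin{equation}\label{up2}
u(r,t)\le c_\sigma(r)+(C_0+1)\sigma\qquad\text{for }\sigma\le r\le N^{-\ep}\sqrt{t_0}.
\end{equation}
Moreover, $\lambda(t)\le\Lambda_0\lambda_*(t)$ for large $t$, where $\Lambda_0$ depends only on $n$.
\end{proposition}

\subsection{Thin necks open}

\begin{lemma}\label{lem:open}
Let Assumption \ref{ass} hold. Suppose that $\lambda(t_0)\ge\ell>0$ and
\begin{equation}\label{thin}
u(r,t)\le\frac r{32n}\qquad\text{for }r\ge\ell,\quad t_0\le t\le t_0+r^2,\quad t<T.
\end{equation}
Then the flow opens.
\end{lemma}

\begin{proof}
Put $\ell_j=2^j\ell$. By \eqref{thin} and \eqref{sublin} we can choose $h_j\le\ell_j/(8n)$, with $h_j=o(\ell_j)$, such that $u(3\ell_j,t)<h_j$ for $t_0\le t\le t_0+9\ell_j^2$. Define $t_{j+1}=t_j+4h_j(\ell_j+h_j)$. Then $t_{j+1}-t_j\le\ell_j^2$, so $t_{j+1}\le t_0+2\ell_j^2$. Also $t_{j+1}=o(\ell_j^2)$.

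Suppose $\lambda(t_j)\ge\ell_j$. For $|z|\le h_j$ and $t_j\le t\le t_{j+1}$, let
\[
S(z,t)=\ell_j-h_j+\frac{z^2}{2h_j}+\frac{t-t_j}{4h_j}.
\]
Then $\ell_j/2\le S<3\ell_j$, and
\[
\frac{S_{zz}}{1+S_z^2}-\frac{n-1}S\ge\frac1{2h_j}-\frac{2(n-1)}{\ell_j}>\frac1{4h_j}=S_t .
\]
We have $R>S$ at $t=t_j$, and $R>3\ell_j>S$ at $|z|=h_j$. Hence $R>S$, and $\lambda\ge\ell_j/2$, as long as the flow exists in $[t_j,t_{j+1}]$. By Lemma \ref{lem:compact}(ii), $T>t_{j+1}$, and $\lambda(t_{j+1})\ge S(0,t_{j+1})=\ell_{j+1}$.

By induction this holds for every $j$. Lemma \ref{lem:basic}(iii) forces $t_j\to\infty$. Since $t_{j+1}=o(\ell_j^2)$, we get $\lambda(t)/\sqrt t\to\infty$.
\end{proof}

For each $\delta>0$, \eqref{sublin} gives \eqref{thin} with $\ell=\delta\sqrt{t_0}$ once $t_0$ is large. Therefore
\begin{equation}\label{crit}
\lambda(t_0)\ge\delta\sqrt{t_0}\ \text{ for one }t_0\ge T_\delta\quad\Longrightarrow\quad\text{the flow opens},
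\end{equation}
where $T_\delta$ depends only on $n$, $\delta$ and the constants in \eqref{sublin}. Together with Lemma \ref{lem:compact}(ii), this proves the trichotomy in Theorem \ref{th:main}.

\subsection{The height in the parabolic zone}

\begin{lemma}\label{lem:outer}
Let the flow be critical and let $\ep>0$. There is $\delta\in(0,\frac12)$ such that \eqref{up1} holds for large $t_0$ and $|t-t_0|\le\delta t_0$. If $f=u_0$, then for each fixed $\delta'\in(0,\delta]$ and large $t_0$,
\begin{equation}\label{outlow}
u(\delta'\sqrt{t_0},t)\ge(1-\ep)m_0\qquad\text{for }|t-t_0|\le\delta t_0 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: rescaling and smoothing.} Put $\rho=\sqrt{t_0}$, $\beta=f(\rho)/\rho\to0$, and
\[
U(y,s)=\frac{u(\rho y,\rho^2s)}{f(\rho)},\qquad g(y)=\frac{f(\rho y)}{f(\rho)},\qquad0\le s\le2 .
\]
Where $U>0$,
\[
U_s=aU_{yy}+\frac{n-1}yU_y,\qquad a=(1+\beta^2U_y^2)^{-1}.
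\]
All constants below are independent of $t_0$. The function $g$ is nondecreasing, $g(1)=1$, and $g\le C(1+y)^k$ for some $k\ge1$. We extend it by $0$ to $y<0$, and regard functions of $y\ge0$ as radial functions on $\R^n$. The function $V=e^{s\Delta}g$ is uniformly Lipschitz on $E=\{y\le1,\ \frac12\le s\le2\}$, and $V(0,1)=m_0/f(\rho)\ge c>0$.

For $\gamma\in(0,1)$, let $G^\pm$ be the radial mollification of $g(|x|\pm\gamma)$ at scale $\gamma$, and let $V^\pm=e^{s\Delta}G^\pm$. Then
\[
g(y-2\gamma)\le G^-\le g\le G^+\le g(y+2\gamma).
\]
The functions $V^\pm$ and their first two spatial derivatives are bounded by $C_\gamma(1+y)^k$. By monotonicity, $\int_j^{j+1}(G^+-G^-)\,dy\le4\gamma g(j+3)$. Hence $|V^\pm-V|\le C\gamma$ on $E$.

\emph{Step 2: the upper bound.} Choose $\kappa_0$ so large that $B_0=e^{\kappa_0s}(1+y^2)^k$ and $B=e^{\kappa_0s}(1+y^2)^{k+1}$ both satisfy
\[
w_s\ge aw_{yy}+\frac{n-1}yw_y+1\qquad\text{for every }a\in[0,1].
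\]
Since $U$ grows at most linearly, comparison gives $U\le CB_0$. Fix $\eta>0$ and put $W=V^++\eta B$. Then $U<W$ at $s=0$, and also for $y\ge Y(\eta)$. At a positive maximum of $U-W$ we have $|U_y|=|W_y|\le C_{\gamma,\eta}$. There,
\[
\Delta W+\eta\le W_s\le U_s\le aW_{yy}+\frac{n-1}yW_y\le\Delta W+C_{\gamma,\eta}\beta^2 .
\]
This is impossible for large $t_0$. So $U\le V^++\eta B$.

\emph{Step 3: the lower bound.} Let $f=u_0$ and $W=V^--\eta(B-\ln y)$. Since $\Delta\ln y\ge0$, we have $W_s\le\Delta W-\eta$. Also $W\le U$ at $s=0$, and $W<0$ outside an interval $[y_0,Y]\subset(0,\infty)$ independent of $t_0$. The flow is critical, so $\lambda(t)<y_0\rho$ on $[0,2t_0]$ for large $t_0$. Thus $U$ is smooth near a positive maximum of $W-U$, and the computation of Step 2 excludes such a maximum. So $U\ge V^--\eta(B-\ln y)$.

To conclude, choose $\delta$ so that $|V/V(0,1)-1|\le\ep/2$ for $y\le\delta$, $|s-1|\le\delta$. Then take $\gamma$ and $\eta$ small, and finally $t_0$ large.
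\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}

Lemma \ref{lem:outer} gives $\delta$ and \eqref{up1}.

\paragraph{Step 1: a catenoidal supersolution for $n=2$.} Here $\mu=m_0/\ln N$. Put $\rho=N^{-\ep}\sqrt{t_0}=m_0N^{1-\ep}$. Let $\sigma(t)$ decrease linearly from $2m_0$ at time $(1-\delta)t_0$ to $(1+3\ep)\mu$ at time $(1-\delta/2)t_0$, and stay constant afterwards. For $|t-t_0|\le\delta t_0$ and $\sigma(t)\le r\le\rho$, define
\[
w=c_\sigma(r)+(C_0+1)\sigma-\mu\frac{r^2}{\rho^2}\ \ge\ c_\sigma(r)+C_0\sigma .
\]
Since $c_\sigma'\ge\sigma/r\ge\mu r/\rho^2$, we have $|w_r|\le c_\sigma'$. Also $w_{rr}\le c_\sigma''<0$. Therefore
\[
Q[w]\le Q[c_\sigma]-\frac{2\mu}{\rho^2}=-\frac{2m_0N^{2\ep}}{t_0\ln N}.
\]
On the other hand $\partial_\sigma c_\sigma(r)\le\ln(2r/\sigma)\le2\ln N$ and $-4m_0/(\delta t_0)\le\sigma'\le0$. So $w_t\ge-Cm_0\ln N/(\delta t_0)$, and $w$ is a supersolution for large $t_0$.

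At the initial time, $w\ge2m_0\ge u$ by Lemma \ref{lem:outer}. At $r=\sigma$, $w\ge C_0\sigma\ge u$ by \eqref{cone}. At $r=\rho$, since $\sigma\ln(\rho/\sigma)$ increases for $\sigma<\rho/e$,
\[
w\ge\sigma\ln\frac\rho\sigma\ge(1+3\ep)(1-\ep)\mu\ln N\ge(1+\ep)m_0\ge u .
\]
Hence $u\le w$, which gives \eqref{up2}.

\paragraph{Step 2: the bound on the radius.} Take $\ep=\frac13$. We check \eqref{thin} with $\ell=\Lambda_0\mu$ and $t_0$ large. For $r\ge\delta\sqrt{t_0}/2$ it follows from \eqref{sublin}. For smaller $r$ we have $r^2\le\delta t_0/2$, so \eqref{up1} and \eqref{up2} apply.

If $n\ge3$, then $u\le2b_n\mu$, and $\Lambda_0=64nb_n$ works. If $n=2$ and $r\ge\rho$, then $u\le2m_0=o(r)$. If $n=2$ and $2\mu\le r\le\rho$, then $u\le2\mu(\ln(r/\mu)+C_0+1)$. This is at most $r/64$ once $r\ge\Lambda_0\mu$, for an absolute constant $\Lambda_0$.

The flow does not open, so Lemma \ref{lem:open} gives $\lambda(t_0)<\Lambda_0\mu$. \qed

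\section{The lower estimate on the neck}\label{s:lower}

We keep the notation $m_0,\mu,N$, now with $f=u_0$.

\begin{proposition}[Lower estimate]\label{prop:lower}
Let Assumption \ref{ass} hold, let $u_0$ be doubling and let the flow be critical. There are $0<\nu<\Lambda$ with the following properties. For each $\ep\in(0,\frac13)$ there are $\delta,\delta'>0$ such that, for large $t_0$,
\begin{equation}\label{low1}
u(r,t)\ge(1-3\ep)\,\mu\,\varphi(r/\mu)\qquad\text{for }\Lambda\mu\le r\le\delta'\sqrt{t_0},\quad|t-t_0|\le\delta t_0/2,
\end{equation}
where $\varphi(y)=\ln(y/\Lambda)$ if $n=2$, and $\varphi(y)=b_n(1-(\Lambda/y)^{n-2})$ if $n\ge3$. For each $\tau>0$ and large $t_0$,
\begin{equation}\label{low2}
\nu\mu\le\lambda(t)\le\Lambda\mu\qquad\text{for }|t-t_0|\le\tau\mu^2 .
\end{equation}
\end{proposition}

The three lemmas below concern arbitrary flows of necks. We will also apply them after parabolic rescaling.

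\subsection{Two subsolutions for the height}

\begin{lemma}\label{lem:sub}
Suppose that $\lambda(t)\le\nu<\rho$ and $u(\rho,t)\ge h$ on $[t_1,t_2]$. Then, for $\nu\le r\le\rho$ and $t_1\le t\le t_2$,
\[
u(r,t)\ge hP(r)\big(1-2e^{-(t-t_1)/\rho^2}\big),\qquad P(r):=\frac{\int_\nu^rs^{1-n}ds}{\int_\nu^\rho s^{1-n}ds}.
\]
\end{lemma}

\begin{proof}
Put $g=e^{-(t-t_1)/\rho^2}$ and $w=hP\,\big(1-g(2-r^2/\rho^2)\big)$. Then $w\le u$ on the parabolic boundary. The function $P$ is harmonic, increasing and concave. So, where $w>0$,
\[
\Delta w=\frac{hg}{\rho^2}(4rP'+2nP),\qquad w_{rr}\le\frac{hg}{\rho^2}(4rP'+2P).
\]
Consequently $Q[w]\ge\Delta w-(w_{rr})_+\ge2(n-1)hgP/\rho^2\ge w_t$ there. Hence $w\le u$.
\end{proof}

Let $\psi=q^2$ on $[1,3]$, where $q=1-(r-2)^2$. Then $\psi''=8-12q$ and $|\psi'|\le\min(4q,2)$. So there is $\kappa=\kappa(n)$ such that
\begin{equation}\label{bump}
a\psi''-(n-1)|\psi'|\ge6-(4n+8)q\ge-\kappa\psi\qquad\text{for all }a\in[\tfrac34,1].
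\end{equation}

\begin{lemma}\label{lem:small}
Suppose that $u(1,t_1)\ge h$, where $0<h\le\frac14$.
\begin{enumerate}
\item[(i)] If $\lambda<1$ on $[t_1,t]$, then $u(2,t)\ge he^{-\kappa(t-t_1)}$.
\item[(ii)] If the flow is immortal and $\lambda\le\nu\le\frac12$ on $[t_1,t_1+8]$, then $h\le C\nu\ln(1/\nu)$ when $n=2$, and $h\le C\nu$ when $n\ge3$. Here $C=C(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $he^{-\kappa(t-t_1)}\psi(r)$ has slope at most $\frac12$ in absolute value. By \eqref{bump} it is a subsolution of \eqref{eq} on $[1,3]$. It starts below $u$, because $u$ is monotone in $r$. This proves (i).

For (ii), apply Lemma \ref{lem:sub} with $\rho=2$ and height $he^{-8\kappa}$. With \eqref{cone} it gives
\[
2C_0\nu\ge u(2\nu,t_1+8)\ge\tfrac12he^{-8\kappa}P(2\nu).
\]
Finally $P(2\nu)=\ln2/\ln(2/\nu)$ if $n=2$, and $P(2\nu)\ge\frac12$ if $n\ge3$.
\end{proof}

\subsection{An immortal flow cannot almost pinch}

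Lemma \ref{lem:small} prevents the neck from staying small. The flux prevents it from becoming small even for a moment.

\begin{lemma}\label{lem:nopinch}
Given $h,\tau,\nu_1>0$, there is $\nu=\nu(n,h,\tau,\nu_1)>0$ with the following property. If an immortal flow of necks satisfies $\lambda(0)\ge\nu_1$ and $u(1,t)\ge h$ on $[0,\tau]$, then $\lambda>\nu$ on $[0,\tau]$.
\end{lemma}

\begin{proof}
We may assume $h\le\frac14$. Note that $\lambda<1$ on $[0,\tau]$.

\emph{Step 1: a positive flux at $r=2$.} By \eqref{mono}, $\lambda\ge\nu_1/2$ on $[0,t_1]$, where $t_1=\nu_1^2/(4n)$. We may assume $t_1<\tau$. Lemma \ref{lem:flux} gives $\Phi(\cdot,t_1)\ge\gamma$ on $[\lambda(t_1),3]$, for some $\gamma=\gamma(n,\nu_1)\in(0,\frac12]$.

Compare $\Phi$ with $\Psi=\gamma e^{-\kappa(t-t_1)}\psi$ on $[1,3]\times[t_1,\tau]$. Where $\Phi<\Psi$ we have $1-p^2\ge\frac34$. So \eqref{flux} and \eqref{bump} give $\Phi\ge\Psi$. In particular $\Phi(2,t)\ge\gamma e^{-\kappa\tau}$ on $[t_1,\tau]$.

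\emph{Step 2: comparison with a small catenoid.} Choose $\nu<\nu_1/2$ so small that
\[
\nu^{n-1}<\gamma e^{-\kappa\tau},\qquad c_\nu(2)<he^{-8\kappa},
\]
and that the conclusion of Lemma \ref{lem:small}(ii) fails. Suppose that $\lambda$ first reaches $\nu$ at a time $t_2\in(t_1,\tau]$. Then $\Phi\ge\nu^{n-1}$ on the parabolic boundary of
\[
\{\lambda(t)\le r\le2,\ t_1\le t\le t_2\},
\]
and hence in this whole set, by \eqref{flux}. By \eqref{order}, $u(\cdot,t_2)\ge c_\nu$ on $[\nu,2]$. In other words,
\begin{equation}\label{inside}
R(z,t)\le R_\nu(z)\qquad\text{for }|z|\le c_\nu(2)
\end{equation}
at $t=t_2$.

As long as $\lambda<1$ and $t\le t_2+8$, Lemma \ref{lem:small}(i) gives $u(2,t)>c_\nu(2)$. This is \eqref{inside} at the endpoints, so comparison for \eqref{eqR} preserves \eqref{inside}. In particular $\lambda\le\nu$. By continuity this remains true on all of $[t_2,t_2+8]$, which contradicts Lemma \ref{lem:small}(ii).
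\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

By Proposition \ref{prop:upper} there is $\Lambda$ such that $\lambda\le\Lambda\mu$ on $[t_0/2,2t_0]$ for large $t_0$. Take $\delta$ from Lemma \ref{lem:outer}, and choose $\delta'\le\delta$ with $2e^{-\delta/(2\delta'^2)}\le\ep$. Apply Lemma \ref{lem:sub} on $[\Lambda\mu,\delta'\sqrt{t_0}]$ from time $(1-\delta)t_0$, using \eqref{outlow}. We get
\[
u\ge(1-\ep)^2m_0P\qquad\text{for }|t-t_0|\le\delta t_0/2 .
\]
If $n\ge3$, then $m_0P(r)\ge\mu\varphi(r/\mu)$. If $n=2$, then $\ln(\delta'\sqrt{t_0}/(\Lambda\mu))\sim\ln N$, so $m_0P(r)=(1+o(1))\mu\varphi(r/\mu)$. This proves \eqref{low1}.

Now take $\ep=\frac16$ and use $2\Lambda\mu$ as the unit of length. By \eqref{low1}, the rescaled flow satisfies $u(1,t)\ge h$ for a fixed $h\in(0,\frac14]$, on a time interval centered at $t_0$ whose length tends to infinity. By Lemma \ref{lem:small}(ii), every subinterval of length $8$ contains a time at which $\lambda\ge\nu_1=\nu_1(n,h)>0$. Lemma \ref{lem:nopinch}, applied from these times on intervals of length $8$, gives the lower bound in \eqref{low2}. \qed

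\section{Convergence to the catenoid}\label{s:conv}

The following Liouville theorem requires no sign on the mean curvature.

\begin{proposition}\label{prop:liouville}
Consider an eternal flow of necks with $\lambda_-:=\inf\lambda>0$ and $\lambda_+:=\sup\lambda<\infty$. If $u(r,t)/c_1(r)\to1$ as $r\to\infty$, uniformly in $t$, then $M_t\equiv\Cat_1$.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the set of time translates of the flow and of their limits. By Lemma \ref{lem:compact}(i) it is compact. Its elements satisfy $\lambda_-\le\lambda\le\lambda_+$ and the same uniform asymptotics. By (F3), $p\to0$ as $r\to\infty$, uniformly on $\mathcal H$.

\emph{Step 1: $\lambda_-^{n-1}\le\Phi\le\lambda_+^{n-1}$ on $\mathcal H$.} Fix $\delta\in(0,1)$ and suppose that $\sup(\Phi-\delta r^{n-1})>\lambda_+^{n-1}$. The function is negative for large $r$, and less than $\lambda_+^{n-1}$ at the neck. So the supremum is attained by an element of $\mathcal H$ at a point with $r>\lambda(t)$. There $\delta<p<1$ and
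\[
\Phi_t=0,\qquad\Phi_r=\delta(n-1)r^{n-2},\qquad\Phi_{rr}\le\delta(n-1)(n-2)r^{n-3}.
\]
Dividing \eqref{flux} by $\delta(n-1)r^{n-3}$ gives
\[
0\le(n-2)(1-p^2)-(n-1)+(n-1)p\delta\le p^2-1<0,
\]
a contradiction.

Similarly, if $\inf(\Phi+\delta r^{n-1})<\lambda_-^{n-1}$, the infimum is attained at a point with $r>\lambda(t)$. There \eqref{flux} gives $0\ge-(n-2)+(n-1)=1$, again a contradiction. Let $\delta\to0$.

\emph{Step 2: $\lambda_\pm=1$.} Suppose $\lambda_+>1$, and choose an element of $\mathcal H$ with $\lambda(0)=\lambda_+$. By Step 1 and the reverse of \eqref{order}, $u(\cdot,0)\le c_{\lambda_+}$. In every dimension $c_\mu(r)/c_1(r)\to\mu$ as $r\to\infty$. So there is $L$ with $u(L,t)<c_{\lambda_+}(L)$ for all $t$. Comparison for \eqref{eqR} gives
\[
R(z,t)\ge R_{\lambda_+}(z)\qquad\text{for }|z|\le c_{\lambda_+}(L),\quad t\ge0,
\]
with strict inequality at the endpoints. By the strong maximum principle the inequality is strict at $z=0$ for $t>0$. This contradicts $\lambda\le\lambda_+$.

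The same argument with all inequalities reversed excludes $\lambda_-<1$. Thus $\lambda\equiv1$, and $\Phi\equiv1$ by Step 1. Hence $u\equiv c_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The trichotomy was proved after \eqref{crit}. Let the flow be critical and $u_0$ doubling. Take $t_k\to\infty$, put $\mu_k=\lambda_*(t_k)$, and consider the flows $\mu_k^{-1}M_{t_k+\mu_k^2t}$. By \eqref{low2} and Lemma \ref{lem:compact}(i), a subsequence converges to an eternal flow of necks with $\nu\le\lambda\le\Lambda$. Call its height $u_\infty$.

After rescaling, the time intervals and the outer radii in \eqref{up1}, \eqref{up2} and \eqref{low1} tend to infinity. Let $k\to\infty$ and then $\ep\to0$. For all $t\in\R$ and $r>\max(1,\Lambda)$ we obtain
\begin{align*}
\ln(r/\Lambda)&\le u_\infty(r,t)\le c_1(r)+C_0+1&&\text{if }n=2,\\
b_n\big(1-(\Lambda/r)^{n-2}\big)&\le u_\infty(r,t)\le b_n&&\text{if }n\ge3.
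\end{align*}
By Proposition \ref{prop:liouville} the limit is the static catenoid $\Cat_1$. Since the sequence was arbitrary,
\begin{equation}\label{spacetime}
\lambda_*(t_0)^{-1}M_{t_0+\lambda_*(t_0)^2t}\to\Cat_1\qquad\text{as }t_0\to\infty,
\end{equation}
smoothly on compact subsets of space-time. Both conclusions follow.
\end{proof}

\section{Existence and sharpness of the threshold}\label{s:threshold}

Existence is proved by interpolation, as in \cite{CS}. The uniform control that we need comes from Lemma \ref{lem:nopinch}.

\begin{proof}[Proof of Theorem \ref{th:threshold}(i)]
Write $M_0=\{r=R(z)\}$. We choose necks $R^-\le R\le R^+$, equal to $R$ near $\pm b$, as follows. We require $R^-(z_1)<z_1/C_0$ at some $z_1\in(0,b)$. This violates \eqref{cone}, so the flow of $R^-$ pinches. We require $R^+(0)\ge\ell$ with $\ell$ large. The constants in \eqref{sublin} do not depend on this choice, so Lemma \ref{lem:open} with $t_0=0$ shows that the flow of $R^+$ opens.

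For $s\in[0,1]$, the necks $(1-s)R^-+sR^+$ satisfy Assumption \ref{ass}, with uniform constants in Lemma \ref{lem:basic}. Let $I$ be the set of $s$ for which the flow is immortal, and $O\subset I$ the set for which it opens.

The set $O$ is open in $[0,1]$, by \eqref{crit} with $\delta=1$ and continuous dependence. The set $I$ is closed. Indeed, for each $\tau$, Lemmas \ref{lem:basic}(iii) and \ref{lem:nopinch} give a positive lower bound for $\lambda$ on $[0,\tau]$ which is uniform over $s\in I$. By continuous dependence, a limit of such flows cannot pinch.

Since $1\in O$, $0\notin I$ and $[0,1]$ is connected, $O\ne I$. Any $s\in I\setminus O$ gives a critical flow.
\end{proof}

Chen and Sun \cite{CS} use the monotonicity of distance to show that two disjoint necks cannot both shrink to the origin. To cover steady and growing necks we use linear instability, a familiar mechanism in threshold theorems for parabolic equations; see \cite{Pol}.

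\begin{proof}[Proof of Theorem \ref{th:threshold}(ii)]
Inclusions are preserved. So a flow with $\widetilde K_0\supset K_0$ cannot open, and a flow with $\widetilde K_0\subset K_0$ cannot pinch. It remains to exclude that both flows are critical. Suppose they are. By symmetry we may assume $\widetilde K_0\subsetneq K_0$.

\emph{Step 1: both flows approach the same catenoid.} We have $\widetilde R\ge R$, and $\widetilde\lambda(t)>\lambda(t)$ for $t>0$ by the strong maximum principle. On the other hand $\widetilde m\le m$, so $\widetilde\lambda_*\le\lambda_*$ for large $t$. Theorem \ref{th:main} gives
\[
0<q(t):=\widetilde\lambda(t)/\lambda(t)-1\to0 .
\]
Fix $\tau>2$. There are $t_k\to\infty$ with $q(t_k+\tau\lambda(t_k)^2)\le q(t_k)$. Otherwise $q$ would increase along an orbit of the map $t\mapsto t+\tau\lambda(t)^2$, and such orbits tend to infinity.

Rescale both flows about time $t_k$ by the factor $\lambda(t_k)^{-1}$. By \eqref{spacetime} both converge to $\Cat_1$. Let $d_k>0$ be the rescaled difference $\widetilde R-R$, normalized by $d_k(0,0)=1$. By the choice of $t_k$,
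\begin{equation}\label{nogrowth}
\limsup_{k\to\infty}d_k(0,\tau)\le1 .
\end{equation}
The function $d_k$ solves a linear parabolic equation. Its coefficients converge, smoothly on compact sets, to those of $d_t=\mathcal Ld$, where $\mathcal L$ is the linearization of the right-hand side of \eqref{eqR} at $R_1$.

\emph{Step 2: instability.} Dilations give the solution $J=R_1-zR_1'$ of $\mathcal LJ=0$. It is even and positive at $0$. It changes sign: for $n=2$ it equals $\cosh z-z\sinh z$, and for $n\ge3$ we have $R_1'/R_1\to\infty$ as $z\to b_n$. Fix $Z$ slightly larger than its first positive zero. By strict monotonicity of the principal eigenvalue with respect to the domain, there are $\omega>0$ and $\chi>0$ on $(-Z,Z)$ with $\mathcal L\chi=\omega\chi$, $\chi(\pm Z)=0$ and $\chi(0)=1$.

By Harnack's inequality, $d_k(\cdot,1)\ge c\chi$ on $[-Z,Z]$ for large $k$, with $c>0$ independent of $\tau$. So $d_k$ dominates the solution of its own equation on $[-Z,Z]\times[1,\tau]$ with initial value $c\chi$ and zero boundary values. These solutions converge to $ce^{\omega(t-1)}\chi$. Then \eqref{nogrowth} gives $ce^{\omega(\tau-1)}\le1$, which is false for large $\tau$.
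\end{proof}

\section{Convergence to the double plane}\label{s:plane}

\begin{proof}[Proof of Theorem \ref{th:plane}]
\emph{Step 1: necessity.} Suppose that $T=\infty$ and $\lambda(t)\to0$. The flow is then critical. Given $\nu>0$, choose $t_1$ with $\lambda\le\nu$ on $[t_1,\infty)$. For large $\rho$, Lemma \ref{lem:small}(i), applied at scale $\rho$ from time $0$, gives
\[
u(2\rho,t_1)\ge\tfrac12\min(u_0(\rho),\rho/4).
\]
Lemma \ref{lem:small}(ii), applied at scale $2\rho$ from time $t_1$, then gives
\[
\min(u_0(\rho),\rho/4)\le\begin{cases}C\nu\ln(2\rho/\nu)&\text{if }n=2,\\ C\nu&\text{if }n\ge3,\end{cases}
\]
with $C=C(n)$. Let $\rho\to\infty$ and then $\nu\to0$. For $n\ge3$ we get $u_0\equiv0$, which is impossible. For $n=2$ we get $u_0(\rho)=o(\ln\rho)$. This argument does not use $u_0(r)=o(r)$, so it also rules out ends of linear growth.

\emph{Step 2: sufficiency.} Let $n=2$, $u_0(r)=o(\ln r)$, and let the flow be critical. For each $\eta>0$ there is $C_\eta$ such that the doubling function $f(r)=\eta\ln(1+r)+C_\eta$ dominates $u_0$. For this $f$ we have $m(t)\sim\frac\eta2\ln t$, so $\lambda_*(t)\to\eta$. Proposition \ref{prop:upper} with $\ep=\frac13$ gives
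\[
\limsup_{t\to\infty}\lambda(t)\le\Lambda_0\eta,\qquad
\limsup_{t\to\infty}u(r,t)\le c_{2\eta}(r)+2(C_0+1)\eta\quad\text{for }r>2\eta .
\]
The constants $\Lambda_0$ and $C_0$ do not depend on $\eta$. So $\lambda(t)\to0$ and $u(\cdot,t)\to0$ locally uniformly. By (F3) the convergence is smooth away from the axis.

\emph{Step 3: bounded ends.} If $u_0(\infty)=h<\infty$, then $u_0$ is doubling and $m(t)\to h$. Theorem \ref{th:main} gives $\lambda(t)\sim\lambda_*(t)\sim2h/\ln t$. For fixed $r>0$, the bounds \eqref{up2} and \eqref{low1}, with $\ep$ arbitrarily small, give
\[
u(r,t)\sim\lambda_*(t)\ln\frac1{\lambda_*(t)}\sim\frac{2h\ln\ln t}{\ln t}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGX} M. Alfaro, T. Giletti and D. Xiao, \emph{The Bramson correction in the Fisher-KPP equation: from delay to advance}, arXiv:2410.07715.

\bibitem{AAG} S. Altschuler, S. B. Angenent and Y. Giga, \emph{Mean curvature flow through singularities for surfaces of rotation}, J. Geom. Anal. 5 (1995), 293--358.

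\bibitem{Ang} S. B. Angenent, \emph{Shrinking doughnuts}, in Nonlinear diffusion equations and their equilibrium states 3, Birkh\"auser, 1992, 21--38.

\bibitem{BK} R. H. Bamler and B. Kleiner, \emph{On the Multiplicity One Conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{BLT} T. Bourni, M. Langford and G. Tinaglia, \emph{Collapsing ancient solutions of mean curvature flow}, J. Differential Geom. 119 (2021), 187--219.

\bibitem{CY} B.-L. Chen and L. Yin, \emph{Uniqueness and pseudolocality theorems of the mean curvature flow}, Comm. Anal. Geom. 15 (2007), 435--490.

\bibitem{Chen} J. Chen, \emph{Mean curvature flow with higher multiplicity convergence in manifolds}, arXiv:2612.18561.

\bibitem{CS} J. Chen and A. Sun, \emph{Mean curvature flow with multiplicity 2 convergence in $\R^3$}, Anal. PDE 19 (2026), 1029--1060; arXiv:2312.17457.

\bibitem{CS2} J. Chen and A. Sun, \emph{Mean curvature flow with multiplicity 2 convergence in manifolds}, Math. Ann. 392 (2025), 1943--1964.

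\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Sharp estimates for mean curvature flow of graphs}, J. Reine Angew. Math. 574 (2004), 187--195.

\bibitem{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991), 547--569.

\bibitem{FK} M. Fila and J. R. King, \emph{Grow up and slow decay in the critical Sobolev case}, Netw. Heterog. Media 7 (2012), 661--671.

\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre and L. Ryzhik, \emph{A short proof of the logarithmic Bramson correction in Fisher-KPP equations}, Netw. Heterog. Media 8 (2013), 275--289.

\bibitem{LT} P.-H. Lee and C.-J. Tsai, \emph{Infinite-time singularities with vanishing mean curvature for Lagrangian mean curvature flow in Gibbons--Hawking spaces}, arXiv:2606.28767.

\bibitem{MP} A. Mramor and A. Payne, \emph{Ancient and eternal solutions to mean curvature flow from minimal surfaces}, Math. Ann. 380 (2021), 569--591.

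\bibitem{Pol} P. Pol\'a\v cik, \emph{Threshold solutions and sharp transitions for nonautonomous parabolic equations on $\R^N$}, Arch. Ration. Mech. Anal. 199 (2011), 69--97.

\bibitem{STW} W.-B. Su, C.-J. Tsai and A. Wood, \emph{Infinite-time singularities of the Lagrangian mean curvature flow}, arXiv:2401.02228.

\bibitem{White} B. White, \emph{The avoidance principle for noncompact hypersurfaces moving by mean curvature flow}, arXiv:2401.13966.

\end{thebibliography}

\end{document}
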